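\documentclass{article}
\usepackage{geometry,amsmath,amssymb,amsthm,enumerate,hyperref}

\title{Compact Shimura varieties, arithmetic intersections\\ and period relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Zb}{\overline{\mathbb Z}}
\newcommand{\Gbf}{\mathbf G}
\newcommand{\dbf}{\mathbf d}
\newcommand{\ebf}{\mathbf e}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Fcal}{\mathcal F}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\Rcal}{\mathcal R}
\newcommand{\Scal}{\mathcal S}
\newcommand{\Vcal}{\mathcal V}
\newcommand{\Asf}{\mathsf A}
\newcommand{\pfr}{\mathfrak p}
\newcommand{\ov}{\overline}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\CH}{\widehat{\mathsf{CH}}{}}
\DeclareMathOperator{\ch}{ch}
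\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\cw}{cw}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cas}{Cas}
\DeclareMathOperator{\ach}{\widehat{ch}}
\DeclareMathOperator{\atd}{\widehat{td}}
\DeclareMathOperator{\acw}{\widehat{cw}}
\DeclareMathOperator{\adeg}{\widehat{deg}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\maketitle

\begin{abstract}
We study the compact Shimura varieties attached to the inner forms of a simple group over an arbitrary totally real field. The period relations expected since the work of Shimura and Harris say that the Petersson norm of an arithmetically normalized automorphic form is multiplicative in a cocharacter. We prove an integral form of these relations for the determinant of the Steinberg part of coherent cohomology, in every weight. For groups of type $A$, $B$ and $C$ the period ratios are units away from the level and a fixed finite set of primes; for the other groups this holds up to powers of one constant. For types $A$, $B$ and $C$ we also show that normalized arithmetic Chern numbers are linear in the cocharacter, modulo logarithms of algebraic numbers.
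\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns relations between the Petersson norms of automorphic forms that live on Shimura varieties attached to different inner forms of one group.

The simplest instance occurs over a real quadratic field. Suppose that a Hilbert eigenform of parallel weight two transfers to a form $f$ on a compact quaternionic surface, and to forms $f_1,f_2$ on two Shimura curves, one for each real place. If the three forms are defined over $\Qb$, then Shimura \cite{Shimura} showed that
\begin{equation}\label{eq:shimura}
 \|f\|\big/\big(\|f_1\|\,\|f_2\|\big)\ \in\ \Qb^\times .
\end{equation}
Freixas i Montplet and Sankaran \cite{FS} found a companion identity between the parts of the holomorphic analytic torsions that are new at an auxiliary prime. Inserting both identities into the arithmetic Grothendieck-Riemann-Roch theorem, they matched an arithmetic Chern number of the surface with that of the curves. They observed that sharpening their argument would require an integral version of \eqref{eq:shimura}, and they conjectured that the normalized arithmetic Todd number is the same for all inner forms of $GL_2$.

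The relation \eqref{eq:shimura} is the first case of a general expectation. The automorphic vector bundles of a given infinitesimal character are indexed by the Weyl conjugates $\nu$ of the Hodge cocharacter. The Tate conjecture, combined with the conjectural description of the cohomology of Shimura varieties, predicts that the corresponding Petersson norms are multiplicative in $\nu$. We prove this prediction for determinants, by running the argument of \cite{FS} in the opposite direction.

Let $F$ be a totally real field and let $G^*$ be a quasi-split, simply connected, absolutely almost simple group over $F$. Fix a maximal torus $T$ of
\[
 \Gbf\ :=\ (\mathrm{Res}_{F/\Q}G^*)_{\Qb}\ =\ \prod_{v\mid\infty}\Gbf_v ,
\]
where $\Qb\subset\C$. By a \emph{datum} we mean a triple $\dbf=(G,D,\nu)$ in which
\begin{itemize}
\item $G$ is an inner twist of $G^*$ that is anisotropic over $F$;
\item $D$ is the symmetric space of $G_\infty=G(F\otimes\R)$, assumed to be of positive dimension and equipped with an invariant complex structure;
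\item $\nu$ is a cocharacter of $T/Z(\Gbf)$ that is conjugate to the Hodge cocharacter of $D$.
\end{itemize}
Consider data $\dbf_j=(G_j,D_j,\nu_j)$ and integers $n_j$, for $j=1,\dots,r$, such that
\begin{equation}\label{eq:relation}
 n_1\nu_1+\dots+n_r\nu_r\ =\ 0 .
\end{equation}
The groups $G_j$ need not be distinct. Choose a nonempty finite set $S$ of finite places such that the inner twists $G_j$ are isomorphic at every finite place outside $S$. Identify the groups $G_j(\A_{F,f}^S)$, and fix a sufficiently small compact open subgroup $K$ of this group.

Each face $\sigma$ of a chamber in the building of $\prod_{\pfr\in S}G_j(F_\pfr)$ determines a parahoric subgroup $K_\sigma$, and hence a connected Shimura variety $X_{j,\sigma}$ of level $K_\sigma K$. A weight $\lambda$ of $T$, regular or not, determines a hermitian automorphic vector bundle $\Ecal_{\lambda,\nu_j}$, which carries a sign (Section \ref{sec:bundles}). Fix an integer $N$, smooth projective models of these varieties over $\Zb[1/N]$, and extensions of these bundles.

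A smooth finite dimensional representation $\tau$ of $K$ gives a flat hermitian bundle $\Vcal_\tau$. Let $N_\tau$ be an integer such that the covers defined by $\ker\tau$ extend to finite \'etale covers over $\Zb[1/NN_\tau]$. The order of $\tau(K)$ will always do. For canonical models of abelian type \cite{Kisin}, one may take the product of the rational primes above which $\tau$ is nontrivial. Let $\ebf_{j,\sigma}$ be a generator over $\Zb[1/NN_\tau]$ of the determinant of cohomology of $\Ecal_{\lambda,\nu_j}\otimes\Vcal_\tau$ on $X_{j,\sigma}$, and put
\[
 Q(\dbf_j,\lambda,\tau)\ :=\ \prod_\sigma\ \|\ebf_{j,\sigma}\|_{L^2}^{\,2(-1)^{\dim\sigma}} .
\]
Up to an algebraic factor, this is an alternating product of Petersson norms over the automorphic representations that are Steinberg at $S$ or trivial; see Remark \ref{rmk:periods}. Our main result is the following.

\begin{theorem}\label{thm:periods}
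Assume \eqref{eq:relation}.
\begin{enumerate}[(i)]
\item There is a real number $C>0$ such that, for every $\tau$,
\[
 \prod_j Q(\dbf_j,\lambda,\tau)^{n_j}\ \in\ C^{\dim\tau}\cdot\Zb[1/NN_\tau]^\times .
\]
\item If $G^*$ is of type $A$, $B$ or $C$, then $C$ is algebraic. Thus, after enlarging $N$ once, the product is a unit in $\Zb[1/NN_\tau]$ for every $\tau$.
\end{enumerate}
\end{theorem}

Here are three examples, in which $\sim$ denotes equality up to such units.
\begin{itemize}
\item For holomorphic forms on quaternion algebras, indexed by their sets of split real places, $Q_{\Sigma\sqcup\Sigma'}\sim Q_\Sigma Q_{\Sigma'}$.
\item For unitary groups that are indefinite at one real place, the cocharacter $e_{i_1}+\dots+e_{i_s}$ gives $Q_{i_1\dots i_s}\sim Q_{i_1}\cdots Q_{i_s}$. The left side belongs to signature $(s,n-s)$ and the right side to a ball quotient.
\item For a form of $Sp_6$ that is split at one real place, the cocharacters $\frac12(\pm1,\pm1,\pm1)$ give $Q_{+++}Q_{+--}\sim Q_{++-}Q_{+-+}$. This relates four cohomological degrees on a single variety.
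\end{itemize}

The proof compares each of the two other terms in the arithmetic Riemann-Roch formula. The first comparison extends the torsion identity of \cite{FS} to all groups.

\begin{theorem}\label{thm:torsion}
Assume \eqref{eq:relation}, and give each $D_j$ the metric defined by the Killing form. Then for all $\lambda$ and $\tau$, the holomorphic analytic torsions satisfy
\[
 \sum_j n_j\sum_\sigma(-1)^{\dim\sigma}\ T\big(X_{j,\sigma},\ov{\Ecal}_{\lambda,\nu_j}\otimes\ov\Vcal_\tau\big)\ =\ 0 .
\]
\end{theorem}

We check the corresponding identity on the compact duals, and transport it with the stable trace formula.

For the second comparison, put $\Rcal:=\R/\log|\Qb^\times|$. In Definition \ref{def:phi} we collect the arithmetic Chern numbers of all automorphic vector bundles on a Shimura variety $X$ of the datum $\dbf$, divided by $\chi(X,\Ocal)$, into one linear map $\phi_\dbf$ with values in $\Rcal$. Its source is a space of polynomials that does not depend on $\dbf$. These numbers are taken at the single embedding $\Qb\subset\C$; global heights are recovered by summing over embeddings.

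\begin{theorem}\label{thm:chern}
Assume \eqref{eq:relation}. If $G^*$ is of type $A$, $B$ or $C$, then $\sum_j n_j\phi_{\dbf_j}=0$.
\end{theorem}

In particular, the conjecture of \cite{FS} holds for the compact quaternionic Shimura varieties over any totally real field (Corollary \ref{cor:FS}).

Since no period relation is available as an input, we prove Theorem \ref{thm:chern} in weights where there are no periods at all. The model is the fact that a classical form of weight one is never Steinberg at a prime. An $\ell$-adic argument shows that the Steinberg representation at a split prime $\ell$ is likewise absent from coherent cohomology in a range of small singular weights. In each such weight, Theorem \ref{thm:torsion} and Riemann-Roch give one linear condition on $\sum n_j\phi_{\dbf_j}$. In type $A$ these conditions force it to vanish. In types $B$ and $C$ we also use the known formula for the arithmetic Chern character of the Hodge bundle of an abelian scheme.

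We add some comments on earlier work and on the scope of the results.
\begin{enumerate}
\item Relations for individual forms, up to algebraic factors and under various hypotheses, are due to Shimura, Harris and Yoshida for quaternion algebras \cite{Shimura,Harris93,Yoshida}. For unitary groups, see Harris \cite{Harris97}, Grobner-Harris-Lin \cite{GHL} and Januszewski \cite{Jan}. Integral relations were proved by Prasanna for Shimura curves over $\Q$ \cite{Prasanna}, and conjectured by Ichino-Prasanna for quaternionic Shimura varieties \cite{IP}. These works rely on special values of $L$-functions, which play no role here. We know of no earlier integral relation in higher rank, and of no earlier relation such as the one above for $Sp_6$.

\item Arithmetic volumes have been evaluated for orthogonal Shimura varieties over $\Q$, Shimura curves and ball quotients \cite{Hor,Yuan,BH,Guo}. The linearity in Theorem \ref{thm:chern} is suggested by the conjectures of Maillot-R\"ossler \cite{MR1,MR2}, who proved their formula for abelian schemes in the case of Dirichlet characters. A function field analogue is due to Feng-Yun-Zhang \cite{FYZ}. Theorem \ref{thm:chern} needs no hypothesis on $F$, but it compares arithmetic Chern numbers without evaluating them.

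\item The combination of arithmetic Riemann-Roch with functoriality comes from \cite{Freixas,FS}. Calegari-Venkatesh \cite{CV} use the Cheeger-M\"uller theorem in a similar way. Lemma \ref{lem:dual} is a variant of K\"ohler's computation on compact hermitian symmetric spaces \cite{Koh95}, and Section \ref{sec:steinberg} adapts the slope estimates of Boxer-Pilloni \cite{BP}.

\item Theorem \ref{thm:periods} falls short of the full period conjecture. Varying $\tau$ does not separate automorphic representations with the same restriction to $K$, so we obtain no relation for an individual form. For types $D$, $E_6$ and $E_7$ we do not prove that $C$ is algebraic.
\end{enumerate}

Finally, all our groups are anisotropic. Non-compact Shimura varieties would require an arithmetic Riemann-Roch theorem for singular metrics.

\section{Complex Shimura varieties and automorphic vector bundles}

In this section we fix a datum $\dbf=(G,D,\nu)$ and describe the objects attached to it.

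\paragraph{Notation:} Let $\Phi\supset\Phi^+$ be the roots of $(\Gbf,T)$ and a positive system, $m=|\Phi^+|$, and $\varrho$ the half sum of the positive roots. Let $W$ be the Weyl group, with sign character $\epsilon$. A subscript $v$ refers to the factor $\Gbf_v$. Let $\Scal=\mathrm{Sym}\,X^*(T)_\Q$, with graded pieces $\Scal^k$ and completion $\widehat\Scal$. We view characters of representations as elements of $\widehat\Scal$, and set
\[
 \Pi=\prod_{\alpha>0}\alpha,\qquad \Delta=\prod_{\alpha>0}(e^{\alpha/2}-e^{-\alpha/2}),\qquad \Asf=\Pi/\Delta .
\]
The series $\Asf$ is a $W$-invariant unit. For $\eta\in X_*(T)_\Q$, let $\partial_\eta$ be the derivation of $\widehat\Scal$ with $\partial_\eta\lambda=\la\lambda,\eta\ra$.

\subsection{Automorphic vector bundles}\label{sec:bundles}

Let $M\subset\Gbf$ be the centralizer of $\nu$, with Weyl group $W_\nu$, and put
\[
 \Psi=\{\alpha\in\Phi\mid\la\alpha,\nu\ra=1\},\qquad \pfr^+=\bigoplus_{\alpha\in\Psi}\mathfrak g_\alpha,\qquad d=|\Psi|=\dim D .
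\]
Since $\la\alpha,\nu\ra\in\{0,\pm1\}$ for all roots, every odd function $h$ on $\Phi$ satisfies
\begin{equation}\label{eq:odd}
 \sum_{\alpha\in\Psi}h(\alpha)\ =\ \sum_{\alpha>0}\la\alpha,\nu\ra\,h(\alpha),
\end{equation}
and the right side is linear in $\nu$.

Choose a point $o\in D$ that is algebraic in the compact dual. Identify $(\mathrm{Res}_{F/\Q}G)_{\Qb}$ with $\Gbf$, compatibly with the inner twisting, so that the Hodge cocharacter at $o$ becomes $\nu$. Our sign convention is that the holomorphic tangent space at $o$ is $\pfr^+$. The stabilizer $K_\infty$ of $o$ is a compact real form of $M$.

For a neat compact open subgroup $K'\subset G(\A_{F,f})$, strong approximation shows that
\[
 X\ =\ G(F)\backslash D\times G(\A_{F,f})/K'
\]
is a connected smooth projective variety. It carries an $M$-torsor, so that each representation $E$ of $M$ defines a vector bundle $\Ecal$. The representation $\pfr^+$ defines the tangent bundle. The varieties, the torsors and the action of $G(\A_{F,f})$ are all defined over $\Qb$ \cite{Milne}.

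We always give $E$ a $K_\infty$-invariant hermitian metric that takes algebraic values on $E(\Qb)$. Two such metrics differ by an automorphism of $E$ over $\Qb$, so the hermitian bundle $\ov\Ecal$ is well defined up to isometry over $\Qb$. On $\pfr^+$ we use the Killing form.

For $\lambda\in X^*(T)$, define a virtual representation $E_{\lambda,\nu}$ of $M$ by
\begin{equation}\label{eq:E}
 \ch E_{\lambda,\nu}\ =\ \prod_{\alpha\in\Psi}(1-e^{-\alpha})\sum_{w\in W_\nu}w\big(e^\lambda/\Delta\big).
\end{equation}
By Weyl's formula it is zero if $\lambda$ is singular for $M$. Otherwise it is, up to sign, the irreducible representation with highest weight
\begin{equation}\label{eq:hw}
 \lambda_M-\varrho_M-\tfrac12\textstyle\sum_{\alpha\in\Psi}\alpha .
\end{equation}
Here $\varrho_M$ is the half sum of any positive system for $M$, and $\lambda_M\in W_\nu\lambda$ is dominant for that system. Every irreducible representation of $M$ arises in this way. Determinants of cohomology and analytic torsions are extended to virtual bundles by linearity.

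For a representation $\tau$ as in the introduction, choose a $K$-stable lattice over $\Zb$ and an invariant hermitian form with algebraic values and Gram determinant one. The bundle $\ov\Vcal_\tau$ is obtained by descending $\Ocal\otimes\tau$ from the cover defined by $\ker\tau$.

\begin{remark}\label{rmk:periods}
As the level shrinks, $\varinjlim H^q(X,\Ecal)$ decomposes over $\Qb$ as $\bigoplus\pi_f\otimes H^q[\pi_f]$. Give $\pi_f$ an invariant hermitian form with algebraic values. The Gram determinant of a $\Qb$-basis of $H^q[\pi_f]$ is then the \emph{quadratic period} of $\pi_f$ in degree $q$. In $Q(\dbf,\lambda,\tau)$ it occurs with exponent
\[
 \pm(-1)^q\dim(\pi_f^S\otimes\tau)^K\ \sum_\sigma(-1)^{\dim\sigma}\dim\pi_S^{K_\sigma} .
\]
By a theorem of Casselman, recalled in the proof of Corollary \ref{cor:small}, the last sum is $\pm1$ if $\pi_S$ is Steinberg or $\pi_f$ is trivial, and is zero otherwise. The remaining factor of $Q(\dbf,\lambda,\tau)$ is algebraic. It accounts for congruences and for torsion in coherent cohomology.
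\end{remark}

\subsection{Proportionality}

For $P\in\widehat\Scal$ put
\[
 \pr_\nu(P)=\prod_{\alpha\in\Psi}\alpha\cdot\sum_{w\in W_\nu}w(P/\Pi),\qquad
 \oint P=\text{the constant term of }\sum_{w\in W}w(P/\Pi).
\]
The map $\pr_\nu\colon\widehat\Scal\to\widehat\Scal^{W_\nu}$ is surjective, is linear over $\widehat\Scal^{W_\nu}$, and lowers degrees by $m-d$. By \eqref{eq:E},
\begin{equation}\label{eq:prA}
 \pr_\nu(\Asf e^\lambda)\ =\ \ch E_{\lambda,\nu}\cdot\prod_{\alpha\in\Psi}\frac{\alpha}{1-e^{-\alpha}} .
\end{equation}

Let $J$ be the ideal generated by the $W$-invariants of positive degree. The functional $\oint$ is integration over the flag variety of $\Gbf$, whose cohomology ring is $\Scal/J$. It therefore kills $J$ and induces a perfect pairing on $\Scal/J$, and $\oint e^\lambda=0$ for singular $\lambda$. Moreover $\Scal^k\subset J$ for $k>m$.

Let $\cw\colon\widehat\Scal^{W_\nu}\to H^\bullet(X,\Q)$ be the Chern-Weil homomorphism. It kills the $W$-invariants of positive degree, as these are characteristic classes of flat bundles. Hirzebruch's proportionality theorem, together with localization on the compact dual, gives
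\begin{equation}\label{eq:hirz}
 \int_X\cw(\pr_\nu P)\ =\ \chi(X,\Ocal)\oint P,\qquad \chi(X,\Ocal)\ne0 .
\end{equation}

\section{Arithmetic Chern numbers and arithmetic Grothendieck-Riemann-Roch}

This section puts the theorem of Gillet-Soul\'e into the form that we need. We keep the datum $\dbf$ and the variety $X$.

\subsection{Arithmetic Chern numbers}

Let $\CH^\bullet(X)_\Q$ be the arithmetic Chow ring of $X$ over $\Qb$, formed with the given complex embedding and its conjugate. There is a degree map
\[
 \adeg\colon\CH^{d+1}(X)_\Q\to\Rcal ,
\]
which we normalize by $\adeg a(\eta)=\int_X\eta$ for a differential form $\eta$. The target is a $\Q$-vector space.

\begin{lemma}
There is a unique graded ring homomorphism $\acw\colon\Scal^{W_\nu}\to\CH^\bullet(X)_\Q$ whose extension to $\widehat\Scal^{W_\nu}$ sends $\ch E$ to $\ach(\ov\Ecal)$ for every representation $E$ of $M$.
\end{lemma}

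\begin{proof}
Our class of metrics is stable under direct sums, tensor products and exterior powers. Hence $E\mapsto\ach(\ov\Ecal)$ is a homomorphism of $\lambda$-rings \cite[Theorem 7.3.4]{GS90}. It takes the augmentation ideal to a nilpotent ideal, so it extends to the completion $\widehat\Scal^{W_\nu}$ of the rational representation ring. On both sides, the $k$-th Adams operation acts by $k^l$ in degree $l$. The map is therefore graded.
\end{proof}

\begin{definition}\label{def:phi}
For $P\in\Scal^{m+1}$, set
\[
 \phi_\dbf(P)\ :=\ \frac{\adeg\acw(\pr_\nu P)}{\chi(X,\Ocal)}\ \in\ \Rcal .
\]
We extend $\phi_\dbf$ to $\widehat\Scal$ by projection onto $\Scal^{m+1}$.
\end{definition}

A finite \'etale cover multiplies the numerator and the denominator by its degree. Hence $\phi_\dbf$ does not depend on the level.

\subsection{The Quillen metric}

Let $\ov\Fcal$ be a hermitian bundle on $X$, and let $\zeta_q(s)$ be the zeta function of the positive eigenvalues of the Dolbeault laplacian $\Box$ on $A^{0,q}(X,\Fcal)$. The holomorphic analytic torsion and the Quillen metric are
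\[
 T(X,\ov\Fcal)=\sum_q(-1)^{q+1}q\,\zeta_q'(0),\qquad \|\cdot\|_Q^2=\|\cdot\|_{L^2}^2\,e^{T(X,\ov\Fcal)} .
\]
We follow the normalizations of \cite{GS92}. In particular, the volume form is computed from the K\"ahler form $\frac{i}{2\pi}\sum h_{ab}\,dz_a\wedge d\bar z_b$.

If $f$ is a smooth projective morphism to an open subscheme of the spectrum of a ring of integers, the theorem of Gillet-Soul\'e \cite[Theorem 7]{GS92} states that
\begin{equation}\label{eq:ARR}
 \widehat c_1\big(\ov{\det Rf_*\Fcal}_Q\big)=f_*\big(\ach(\ov\Fcal)\atd(\ov T_f)\big)^{(1)}-a\Big(\int\ch(\Fcal)\td(T_f)R(T_f)\Big)
\end{equation}
in the group $\CH^1_\Q$ of the base. Here $R$ is the additive genus attached to a universal \emph{odd} real power series $R(x)$.

\begin{proposition}\label{prop:ARR}
Fix a smooth projective model of $X$ over $\Zb[1/N]$ to which $\Ecal_{\lambda,\nu}$ extends. Let $\ebf(\tau)$ generate the determinant of cohomology of $\Ecal_{\lambda,\nu}\otimes\Vcal_\tau$ over $\Zb[1/NN_\tau]$.
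\begin{enumerate}[(i)]
\item We have $\|\ebf(\tau)\|_Q\in\|\ebf(1)\|_Q^{\dim\tau}\cdot\Zb[1/NN_\tau]^\times$.
\item In $\Rcal$, we have
\[
 -\log\|\ebf(1)\|_Q^2\ =\ \chi(X,\Ocal)\Big(\phi_\dbf(\Asf e^\lambda)-\sum_{\alpha>0}\la\alpha,\nu\ra\oint\Asf e^\lambda R(\alpha)\Big).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Descend everything to $\Ocal_k[1/NN_\tau]$, for a large number field $k\subset\Qb$. At the other archimedean places of $k$, choose any K\"ahler metric on $X$, any metric on $\Ecal_{\lambda,\nu}$, and an invariant form of determinant one on $\tau$.

On a finite \'etale cover, $\ov\Vcal_\tau$ becomes a constant hermitian bundle with trivial determinant, whose arithmetic Chern character is $\dim\tau$. By the projection formula, twisting by $\ov\Vcal_\tau$ multiplies the right side of \eqref{eq:ARR} by $\dim\tau$. The hermitian line generated by $\ebf(\tau)\otimes\ebf(1)^{-\dim\tau}$ is thus of finite order. A power of the norm of this generator is then the absolute value of a unit, which proves (i).

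Part (ii) follows from \eqref{eq:ARR} at the given embedding. Use \eqref{eq:prA} for the first term, and \eqref{eq:hirz} and \eqref{eq:odd} for the second.
\end{proof}

\section{Holomorphic analytic torsion and the trace formula}

The goal of this section is Theorem \ref{thm:torsion}.

\subsection{A computation on the compact dual}

The bundle of $(0,q)$-forms on $X$ corresponds to the representation $\wedge^q\pfr^+$ of $K_\infty$. Put
\[
 \Lambda_0=\sum_q(-1)^q\wedge^q\pfr^+,\qquad \Lambda_1=\sum_q(-1)^q\big(q-\tfrac d2\big)\wedge^q\pfr^+ .
\]
Write $\CT$ for the constant term of a Laurent polynomial on $T$, and $\ov\Delta=(-1)^m\Delta$.

\begin{lemma}\label{lem:dual}
For every algebraic representation $V$ of $\Gbf$,
\begin{align*}
 \dim(V\otimes\Lambda_0\otimes E_{\lambda,\nu})^M&=\CT\big(\ch V\cdot\ov\Delta\,e^\lambda\big),\\
 \dim(V\otimes\Lambda_1\otimes E_{\lambda,\nu})^M&=\frac12\sum_{\alpha>0}\la\alpha,\nu\ra\CT\Big(\ch V\cdot\ov\Delta\,e^\lambda\coth\frac\alpha2\Big).
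\end{align*}
The first expression is independent of $\nu$, and the second is linear in $\nu$.
\end{lemma}

\begin{proof}
Evaluating $\prod_{\Psi}(1-ze^\alpha)$ and its derivative at $z=1$, we find that $\ch\Lambda_i=b_i\prod_\Psi(1-e^\alpha)$, where
\[
 b_0=1,\qquad b_1=\sum_{\alpha\in\Psi}\Big(\frac{e^\alpha}{e^\alpha-1}-\frac12\Big)=\frac12\sum_{\alpha\in\Psi}\coth\frac\alpha2 .
\]
Apply Weyl's integration formula for $M$. Since $\prod_{\alpha\in\Phi}(1-e^\alpha)=\Delta\ov\Delta$, formula \eqref{eq:E} gives
\[
 \dim(V\otimes\Lambda_i\otimes E_{\lambda,\nu})^M=\frac1{|W_\nu|}\CT\Big(\ch V\cdot\Delta\ov\Delta\,b_i\sum_{w\in W_\nu}w(e^\lambda/\Delta)\Big).
\]
The factor $\ch V\cdot\Delta\ov\Delta\,b_i$ is $W_\nu$-invariant, so the right side equals $\CT(\ch V\cdot\ov\Delta\,b_i\,e^\lambda)$. Each $\ov\Delta\coth(\alpha/2)$ is a Laurent polynomial, and we conclude by \eqref{eq:odd}.
\end{proof}

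\subsection{Transfer to Shimura varieties}

Let $\dbf_j$, $S$ and $K$ be as in the introduction, and write $M_j$ for the group $M$ of $\dbf_j$. We regard test functions as measures. Let $e_{K_\sigma}$ be the Haar probability measure on $K_\sigma$, and let
\[
 f^{EP}_j=\sum_\sigma(-1)^{\dim\sigma}e_{K_\sigma}
\]
be the Euler-Poincar\'e function at $S$.

We use Kottwitz's simple stable trace formula \cite[\S9]{Kot86}, \cite[\S\S2--4]{Kot88}. For a smooth compactly supported test function $f=f_\infty f_j^{EP}f^S$, it reads
\begin{equation}\label{eq:STF}
 \tr\big(f\mid L^2(G_j(F)\backslash G_j(\A_F))\big)\ =\ \sum_{\gamma}SO_\gamma(f_\infty)\,SO_\gamma(f^{EP}_j)\,SO_\gamma(f^S).
\end{equation}
The sum is over the elliptic semisimple stable classes in $G^*(F)$. The stable orbital integrals include Kottwitz's signs, and are zero if the class does not transfer. Moreover, $SO_\gamma(f_j^{EP})$ does not depend on $j$.

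No endoscopic terms occur in \eqref{eq:STF}, for the following reason. At a place of $S$, the signed orbital integrals of the Euler-Poincar\'e function vanish on non-elliptic classes and are constant on each elliptic stable class. This kills every $\kappa$-orbital integral with $\kappa\neq1$.

We also use the fact that singular stable orbital integrals at the real places are determined by the regular ones, in a way that does not depend on the inner form; see \cite{Shelstad} and \cite[\S\S3--4]{Kot88}.

For a representation $\theta$ of $M_j$ and $c\in\R$, consider the multiplicity of the Casimir eigenvalue $c$ on smooth sections of the bundle attached to $\theta\otimes\tau$ on $X_{j,\sigma}$. Let $\mu_j(\theta,c)$ be the sum of these multiplicities over $\sigma$, with signs $(-1)^{\dim\sigma}$. We extend it linearly in $\theta$.

\begin{proposition}\label{prop:transfer}
Let $\theta_j$ be a rational linear combination of representations of $M_j$. Suppose that $\sum_j\dim(V\otimes\theta_j)^{M_j}=0$ for every algebraic representation $V$ of $\Gbf$. Then $\sum_j\mu_j(\theta_j,c)=0$ for every $c$.
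\end{proposition}

\begin{proof}
Choose $c_0$ so large that $L=c_0-\Cas$ is positive on the homogeneous bundles involved. On each irreducible constituent, $L$ is the Bochner laplacian plus a constant. Let $h$ be an even entire function whose Fourier transform lies in $C_c^\infty(\R)$. By finite propagation speed, the operator $h(\sqrt L)$ on $D_j$ is convolution with a smooth compactly supported kernel.

Taking the trace of this kernel over $\theta_j$ gives a test function $f_j$ on $G_{j,\infty}$. For any irreducible admissible representation $\pi$ with Casimir eigenvalue $c_\pi$, we have
\begin{equation}\label{eq:trace}
 \tr\pi(f_j)\ =\ h\big(\sqrt{c_0-c_\pi}\big)\dim(\pi\otimes\theta_j)^{K_{j,\infty}} .
\end{equation}
Unitarity is not needed here. Indeed, if $Lu=xu$, then $\cos(t\sqrt L)u=\cos(t\sqrt x)u$ by uniqueness for the wave equation. We may therefore apply \eqref{eq:trace} to algebraic representations, and the hypothesis yields
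\begin{equation}\label{eq:moments}
 \sum_j\int_{G_{j,\infty}}\tr(g\mid V)\,f_j(g)\,dg=0\qquad\text{for all }V .
\end{equation}

The adjoint quotients of the groups $G_{j,\infty}$ are all identified with one real affine space $\mathfrak c$, and the characters of the representations $V$ span the polynomial functions on $\mathfrak c$. The sum of the direct images on $\mathfrak c$ of the measures $f_j\,dg$ has compact support. By \eqref{eq:moments} and the Stone-Weierstrass theorem, it is zero.

A nonempty fibre of $G_{j,\infty}\to\mathfrak c$ over a regular point is one stable class. By Weyl's integration formula, the density of the direct image of $f_j\,dg$ at a regular class $\gamma$ is $SO_\gamma(f_j)$ times a positive factor independent of $j$. Thus
\[
 \sum_jSO_\gamma(f_j)=0
\]
for regular $\gamma$, and therefore for all semisimple $\gamma$.

Now take $f^S=\tr\tau\cdot e_K$ and sum \eqref{eq:STF} over $j$. The geometric sides cancel, and \eqref{eq:trace} gives
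\[
 \sum_c h\big(\sqrt{c_0-c}\big)\sum_j\mu_j(\theta_j,c)=0 .
\]
The multiplicities have polynomial growth, and the functions $h$ are dense among even Schwartz functions. Each inner sum therefore vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:torsion}]
By the formula of Okamoto-Ozeki \cite{OO}, the laplacian on $A^{0,q}(\Ecal_{\lambda,\nu_j}\otimes\Vcal_\tau)$ is a universal positive multiple of
\[
 |\lambda|^2-|\varrho|^2-\Cas .
\]
This expression depends neither on $q$ nor on $j$. By Lemma \ref{lem:dual} and \eqref{eq:relation}, Proposition \ref{prop:transfer} applies to $\theta_j=n_j\,\Lambda_1\otimes E_{\lambda,\nu_j}$.

The Dolbeault complex is exact on each eigenspace of $\Box$ with positive eigenvalue. On such an eigenspace we may thus replace the weight $q-d/2$ in $\Lambda_1$ by $q$. It follows that the corresponding combination of the functions $\sum_q(-1)^qq\,\zeta_q(s)$ vanishes identically, and we differentiate at $s=0$.
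\end{proof}

\begin{corollary}\label{cor:volume}
The integer $\chi^{St}:=\sum_\sigma(-1)^{\dim\sigma}\chi(X_{j,\sigma},\Ocal)$ is nonzero and independent of $j$.
\end{corollary}

\begin{proof}
By \eqref{eq:hirz} we have $\chi(X_{j,\sigma},\Ecal_{\varrho,\nu_j})=\chi(X_{j,\sigma},\Ocal)$. Independence of $j$ follows from the first formula of Lemma \ref{lem:dual} and Proposition \ref{prop:transfer}, applied to two data with $\tau=1$ and $c=0$. Furthermore, $\chi^{St}$ is a nonzero multiple of $\sum_\sigma(-1)^{\dim\sigma}\mathrm{vol}(K_\sigma)^{-1}$. This is the density of Serre's Euler-Poincar\'e measure, which is nonzero for a semisimple group \cite[\S1]{Kot88}.
\end{proof}

\section{Steinberg representations in small weights}\label{sec:steinberg}

Throughout this section $G^*$ is of type $A$, $B$ or $C$, and $\dbf=(G,D,\nu)$ is a datum. We exhibit weights in which the Steinberg part of coherent cohomology vanishes.

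\subsection{Small weights}

For a real place $v$, define a dominant cocharacter $\varpi_v$ of $T_v$, in the usual coordinates, by
\[
 A_{n-1}\colon\ (1,\dots,1,1-n),\qquad B_n\colon\ (2,\dots,2),\qquad C_n\colon\ (1,0,\dots,0).
\]
Up to the action of $W_v$, the set $\Psi\cap\Phi_v$ is either empty or equal to
\[
 \{e_a-e_b\mid a\le s<b\},\qquad \{e_1\}\cup\{e_1\pm e_b\mid b>1\},\qquad \{e_a+e_b\mid a\le b\},
\]
respectively. By inspection, for each $\xi\in W\varpi_v$,
\begin{equation}\label{eq:sign}
 \text{the integers $\la\alpha,\xi\ra$, for $\alpha\in\Psi$, are all $\ge0$ or all $\le0$.}
\end{equation}

\begin{definition}
A weight $\lambda$ is \emph{small at $v$} if $\la\lambda,\xi\ra<\la\varrho,\varpi_v\ra$ for all $\xi\in W\varpi_v$.
\end{definition}

This is a condition on the component $\lambda_v$ only.

\begin{lemma}\label{lem:weights}
Let $\lambda$ be small at $v$, suppose that $E=\pm E_{\lambda,\nu}$ is irreducible, and let $\xi\in W\varpi_v$. Then there is $k\in\{0,d\}$ such that every weight $\beta$ of $E\otimes\wedge^k\pfr^+$ satisfies $\la\beta,\xi\ra\le-1$.
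\end{lemma}

\begin{proof}
Take $k=0$ in the first case of \eqref{eq:sign}, and $k=d$ in the second. Apply \eqref{eq:hw} with a positive system for $M$ that makes $\xi$ dominant. We find that
\[
 \la\beta,\xi\ra\ \le\ \la\lambda_M,\xi\ra-\frac12\sum_{\alpha>0}|\la\alpha,\xi\ra|\ =\ \la\lambda_M,\xi\ra-\la\varrho,\varpi_v\ra\ <\ 0 . \qedhere
\]
\end{proof}

\subsection{A slope estimate}

Let $\ell$ be a prime such that $\mathrm{Res}_{F/\Q}G$ splits over $\Q_\ell$. Fix $\Qb\subset\Qb_\ell$, and use this embedding to regard $\Gbf$ as a Chevalley group over $\Z_\ell$ with $\Gbf(\Q_\ell)=G(F\otimes\Q_\ell)$. Let $\mathbf N$ and $\mathbf N^-$ be the positive and negative maximal unipotent subgroups, and let $I$ be the Iwahori subgroup containing $\mathbf N(\Z_\ell)$.

Fix a sufficiently small level away from $\ell$, and let $\widetilde X$ be the tower over all levels at $\ell$. We write the action of $\Gbf(\Q_\ell)$ on the left. For $t=\varpi_v(\ell)$, consider the Hecke correspondence
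\[
 p,q\colon\ Y=(I\cap t^{-1}It)\backslash\widetilde X\ \longrightarrow\ X=I\backslash\widetilde X,\qquad p(y)=y,\quad q(y)=ty .
\]
For every automorphic bundle, the action of $t^{-1}$ gives an isomorphism $u\colon q^*\Ecal\to p^*\Ecal$. We put $U=\tr_p\circ u\circ q^*$, with no normalizing factor.

We need two results from $\ell$-adic Hodge theory. Regard $X$ and $Y$ as adic spaces over a large finite extension of $\Q_\ell$.
\begin{enumerate}[(HT1)]
\item There are a parabolic subgroup $P$ with Levi factor $M$ and an equivariant Hodge-Tate period map $\pi\colon\widetilde X\to\Gbf/P$. Modulo $Z(\Gbf)$, the $M$-torsor on $\widetilde X$ is equivariantly isomorphic, up to a Tate twist, to the pullback of the standard $M$-torsor on $\Gbf/P$. All of this is pulled back from the Shimura variety of the adjoint group, where it is compatible with the Galois action. See \cite[Theorem 2.1.3]{CS} for Hodge type, \cite[\S4]{BP} for abelian type, and \cite{DLLZ,RC} in general.
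\item Let $\kappa$ be the projection from the pro-\'etale to the \'etale site. Then $R^i\kappa_*\widehat\Ocal(k)$ is $\Omega^k$ for $i=k,k+1$, and is zero otherwise. Cup product with the logarithm of the cyclotomic character identifies the two nonzero terms \cite[Proposition 6.16, Remark 6.20]{Scholze}. In particular, $\Omega^k[-k]$ is a direct summand of $R\kappa_*\widehat\Ocal(k)$, compatibly with \'etale maps.
\end{enumerate}

\begin{theorem}\label{thm:slope}
If $\lambda$ is small at $v$, then $1-U$ is invertible on $H^\bullet(X,\Ecal_{\lambda,\nu})$.
\end{theorem}

\begin{proof}
We may assume that $E=\pm E_{\lambda,\nu}$ is irreducible. By GAGA we may work on the adic space.

\emph{Step 1: lattices.} The integral model of $\Gbf/P$ gives its standard torsor a $\Gbf(\Z_\ell)$-invariant reduction to integral points. By (HT1) we obtain, on the pro-\'etale site of $X$, a reduction of the $M/Z(\Gbf)$-torsor to $(M/Z(\Gbf))(\widehat\Ocal^+)$. Since $M\to M/Z(\Gbf)$ is finite, its inverse image is a reduction of the $M$-torsor to $M(\widehat\Ocal^+)$. Hence a representation $E'$ of $M$ over $\Z_\ell$ defines a locally free $\widehat\Ocal^+$-lattice
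\[
 \Ecal'^+\subset\Ecal'\otimes\widehat\Ocal .
\]

\emph{Step 2: the action of $t$.} Let $x$ be a point of $\Gbf/P$ with values in a valuation ring, whose reduction lies in the Bruhat cell $\mathbf NwP/P$. In the standard affine chart around $wP$ we can write
\[
 x=n\,n^-wP ,
\]
where $n\in\mathbf N$ and $n^-\in\mathbf N^-$ are integral and $n^-$ reduces to the identity. Then $tx=n_1n_1^-wP$, with $n_1=tnt^{-1}$ and $n_1^-=tn^-t^{-1}$. The element $n_1$ is integral because $\varpi_v$ is dominant.

The reduction of $n_1^-wP$ lies in the closure of the opposite cell $\mathbf N^-wP/P$. This closure meets only the Bruhat cells indexed by $w'\ge w$, and it meets the cell of $w$ only in the point $wP$. We draw two conclusions.
\begin{enumerate}[(a)]
\item The point $tx$ reduces to a cell indexed by some $w'\ge w$.
\item If $w'=w$, then $n_1^-$ is integral. In this case $g=nn^-w$ and $g_1=n_1n_1^-w$ are integral representatives of $x$ and $tx$, and $tg=g_1\,\xi(\ell)$ with $\xi=w^{-1}\varpi_v$.
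\end{enumerate}

\emph{Step 3: a filtration.} List the cells in order of decreasing dimension. Let $Z_i\subset X$ be the locus where $\pi$ reduces to the $i$-th cell; it is well defined because $I$ preserves each cell. The sets $X_i=Z_1\cup\dots\cup Z_i$ are quasi-compact and open, and $p^{-1}X_i\subset q^{-1}X_i$ by (a).

Thus $U$ acts on $R\Gamma(X_i,\Ecal)$ and on $R\Gamma_{Z_i}(X_i,\Ecal)$, compatibly with the localization triangles. It suffices to prove that $1-U$ is invertible on each $H^\bullet_{Z_i}(X_i,\Ecal)$.

\emph{Step 4: contraction.} Fix $i$, let $w$ index the $i$-th cell, and put $\xi=w^{-1}\varpi_v$. Choose $k$ as in Lemma \ref{lem:weights} and set $E'=E\otimes\wedge^k\pfr^+$, so that $\Ecal=\Ecal'\otimes\Omega^k$. By (HT2), the group $H^\bullet_{Z_i}(X_i,\Ecal)$ is, up to a shift, a $U$-equivariant direct summand of the pro-\'etale cohomology
\[
 H^\bullet_{Z_i}\big(X_i,\Ecal'\otimes\widehat\Ocal(k)\big).
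\]
As $X_i$ and $X_{i-1}$ are quasi-compact, the latter is the cohomology of $B[1/\ell]$, where $B$ is the derived $\ell$-adic completion of $R\Gamma_{Z_i}(X_i,\Ecal'^+(k))$.

The operator $U$ on these groups factors through cohomology with supports in
\[
 Z'=q^{-1}Z_i\cap p^{-1}X_i=q^{-1}Z_i\cap p^{-1}Z_i .
\]
At a point of $Z'$, conclusion (b) shows that $u$ is given in integral frames by $\xi(\ell)^{-1}$, up to an element of the finite group $Z(\Gbf)$. This element acts on the $\beta$-weight space of $E'$ by $\ell^{-\la\beta,\xi\ra}$. By Lemma \ref{lem:weights},
\[
 u(q^*\Ecal'^+)\subset\ell\cdot p^*\Ecal'^+
\]
at every point of $Z'$. This is an open condition, so it holds on a neighbourhood of $Z'$.

By excision, $U$ is therefore induced by $\ell U'$ for an endomorphism $U'$ of $B$. Since $B$ is derived $\ell$-complete, $1-\ell U'$ is invertible.
\end{proof}

\begin{corollary}\label{cor:small}
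Suppose that $S$ contains all places above $\ell$, that $K$ is sufficiently small, and that $\lambda$ is small at some real place. Then $Q(\dbf,\lambda,1)$ is algebraic.
\end{corollary}

\begin{proof}
Fix the component of the face $\sigma$ at the places of $S$ not dividing $\ell$, and fix a degree $i$. The representation $H=H^i(\widetilde X,\Ecal_{\lambda,\nu})$ of $\Gbf(\Q_\ell)$, defined as a direct limit, is a sum of local components of automorphic representations. The pullback maps form a complex
\[
 C^a=\bigoplus_{\dim\sigma_\ell=a}H^{K_{\sigma_\ell}} ,
\]
which computes the continuous cohomology of $H$. By Casselman's theorem, an irreducible unitary representation has no continuous cohomology unless its component at each place above $\ell$ is trivial or Steinberg \cite[Chapters X, XI]{BW}.

If one component is trivial, the automorphic representation is trivial by strong approximation. It can contribute to $H$ only if the dual of $\pm E_{\lambda,\nu}$ occurs in $\wedge^i\pfr^+$. By Kostant's theorem this forces $\lambda\in W\varrho$, and such a weight is not small. If all components are Steinberg, then $U$ acts on the Iwahori-fixed line by $(-1)^{2\la\varrho,\varpi_v\ra}=1$. This contradicts Theorem \ref{thm:slope}. Hence $C^\bullet$ is exact.

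The differential $\delta$ of $C^\bullet$ is defined over $\Qb$. So is its adjoint $\delta^*$ for the $L^2$ metrics, because the adjoint of a pullback is a trace map. The canonical generator of $\det C^\bullet$ is defined over $\Qb$, and its norm is a product of rational powers of the determinants of $\delta\delta^*+\delta^*\delta$ on the spaces $C^a$. This norm is therefore algebraic. Up to $\Qb^\times$, the number $Q(\dbf,\lambda,1)$ is a product of powers of such norms.
\end{proof}

\section{Arithmetic Grothendieck-Riemann-Roch and period relations}

We now combine the previous sections. Assume \eqref{eq:relation} and put $\phi=\sum_jn_j\phi_{\dbf_j}$.

\subsection{Comparison of determinants}

By Theorem \ref{thm:torsion}, the product $\prod_jQ(\dbf_j,\lambda,\tau)^{n_j}$ is unchanged when all $L^2$ metrics are replaced by Quillen metrics. Proposition \ref{prop:ARR}(i) then proves Theorem \ref{thm:periods}(i), with
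\[
 C=\prod_jQ(\dbf_j,\lambda,1)^{n_j}.
\]
Next apply Proposition \ref{prop:ARR}(ii) and Corollary \ref{cor:volume}. The terms involving $R$ are linear in $\nu$, so they cancel, and
\begin{equation}\label{eq:key}
 -\log C\ =\ \chi^{St}\cdot\phi(\Asf e^\lambda)\qquad\text{in }\Rcal .
\end{equation}
Thus Theorem \ref{thm:periods}(ii) follows from Theorem \ref{thm:chern}, which asserts that $\phi=0$.

From now on $G^*$ is of type $A$, $B$ or $C$. Write $\widehat\Scal_{\neq v}$ for the power series in the variables belonging to the real places other than $v$.

\begin{proposition}\label{prop:vanish}
If a weight $\lambda_v$ of $T_v$ is small at $v$, then $\phi(\Asf_ve^{\lambda_v}P)=0$ for all $P\in\widehat\Scal_{\neq v}$.
\end{proposition}

\begin{proof}
The map $\phi$ depends on neither $S$ nor $K$. We may therefore enlarge $S$ to contain all places above a prime $\ell$ at which every $\mathrm{Res}_{F/\Q}G_j$ splits, and then shrink $K$. Corollary \ref{cor:small}, the identity \eqref{eq:key} and $\chi^{St}\ne0$ give
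\[
 \phi(\Asf e^{\lambda_v+\lambda'})=0
\]
for every weight $\lambda'$ of the other factors. The series $e^{\lambda'}$ span $\widehat\Scal_{\neq v}$ modulo terms of any given order, and $\Asf/\Asf_v$ is a unit of that ring.
\end{proof}

\subsection{Groups of type $A$}

We first work with a single factor $SL_n$, and drop the subscript $v$. Thus
\[
 \Scal=\Q[x_1,\dots,x_n]/(x_1+\dots+x_n),\qquad m=\tbinom n2 .
\]
Let $e_i$ denote the elementary symmetric polynomials in $n$ variables. Put $p_l=\sum x_i^l$ and $y_i=e^{x_i}-1$.

Consider a weight $\lambda=\sum a_ix_i$ with integers $a_i\ge0$ and $\sum a_i<m$. It is small, since $\la\lambda,\xi\ra\le\sum a_i$ for $\xi\in W\varpi$, while $\la\varrho,\varpi\ra=m$. It is also singular, since two of the $a_i$ must coincide. The corresponding series $e^\lambda$ span the polynomials in $y$ of degree less than $m$. In particular,
\begin{equation}\label{eq:intzero}
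 \oint P(y)=0\qquad\text{if }\deg P<m .
\end{equation}
Note also that $\partial_\eta$ does not increase the degree of a polynomial in $y$.

\begin{lemma}\label{lem:A}
Let $k<m$ or $k=m+1$. Let $\psi$ be a linear form on $\Scal^k$, extended to $\widehat\Scal$ by projection. If $\psi(\Asf\,P(y))=0$ whenever $\deg P<m$, then $\psi=0$.
\end{lemma}

\begin{proof}
If $k<m$, take $P$ homogeneous of degree $k$; then $\psi(\Asf\,P(y))=\psi(P(x))$. Assume now that $k=m+1$.

\emph{Step 1: $\psi$ kills $J^2$.} Define a linear form on polynomials in $n$ independent variables by $L(P)=\psi(\Asf\,P(y))$. It vanishes on homogeneous polynomials of degree different from $m$ and $m+1$, and it equals $\psi(P(x))$ in degree $m+1$. It also vanishes on multiples of $e_1+\dots+e_n$, because $\prod(1+y_i)=1$. Consequently
\[
 L(Pe_i)=-L(Pe_{i+1})
\]
for $i\ge1$ and $P$ homogeneous of degree $m-i$. Applying this twice gives
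\[
 L(Pe_ie_{j+1})=-L(Pe_ie_j)=L(Pe_{i+1}e_j)
\]
for $i,j\ge1$ and $P$ homogeneous of degree $m-i-j$. So in total degree $m+1$, the value $L(Pe_ae_b)$ with $a,b\ge1$ depends only on $P$ and $a+b$. It vanishes for $a=1$, since $e_1(x)=0$. This proves the claim.

\emph{Step 2: $\psi$ has the form $\psi_\eta(P)=\oint\partial_\eta P$.} By Step 1, the linear form $P\mapsto\psi(p_2P)$ on $\Scal^{m-1}$ factors through $\Scal/J$. By duality, there is $\eta\in X_*(T)_\Q$ such that
\[
 \psi(p_2P)=\oint P\,\partial_\eta p_2 .
\]
For an invariant series $f$ without constant term, we have $\psi_\eta(fP)=\oint P\,\partial_\eta f$. Hence $\psi'=\psi-\psi_\eta$ kills the multiples of $p_2$.

Take $f=e_1(y)=\sum_{l\ge2}p_l/l!$, and let $\deg P\le m-2$. Then $\psi(\Asf fP(y))=0$ by hypothesis, and
\[
 \psi_\eta\big(\Asf fP(y)\big)=\oint P(y)\,\partial_\eta f=0
\]
by \eqref{eq:intzero}. Thus $\psi'(\Asf fP(y))=0$.

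If $P$ is homogeneous of degree $m+1-l$ with $l\geq3$, the part of degree $m+1$ of $\Asf fP(y)$ is $p_lP(x)/l!$ plus multiples of $p_2,\dots,p_{l-1}$. By induction on $l$, the form $\psi'$ kills $J$. As $\Scal^{m+1}\subset J$, we obtain $\psi'=0$.

\emph{Step 3: $\eta=0$.} We have $\Asf=1-\frac n{24}p_2+\cdots$. For $P$ homogeneous of degree $m-1$, the hypothesis and \eqref{eq:intzero} give
\[
 0=\psi_\eta\big(\Asf\,P(y)\big)=\oint\partial_\eta\big(P(y)\big)+\oint P(y)\,\partial_\eta\Asf=-\frac n{24}\oint P(x)\,\partial_\eta p_2 .
\]
By duality $\partial_\eta p_2=0$, so $\eta=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:chern} in type $A$]
We return to the whole group. The space $\Scal^{m+1}$ is the sum of the spaces $\bigotimes_v\Scal_v^{k_v}$ with $\sum k_v=1+\sum m_v$. For each such multidegree there is a place $v$ with $k_v<m_v$ or $k_v=m_v+1$.

Fix this $v$, a homogeneous polynomial $P'$ of degree $m+1-k_v$ in the other variables, and a $\Q$-linear map $\iota\colon\Rcal\to\Q$. By Proposition \ref{prop:vanish}, the form $P\mapsto\iota\phi(PP')$ on $\Scal_v^{k_v}$ satisfies the hypothesis of Lemma \ref{lem:A}. It is therefore zero, and so $\phi=0$.
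\end{proof}

\subsection{Groups of type $B$ and $C$}

Let $V_v$ be the spin representation of $\Gbf_v$ in type $B$, and the standard representation in type $C$. For even $l\ge2$, let $\ch_lV_v$ be the part of degree $l$ of its character, and put
\[
 f_l=\sum_{v\mid\infty}\ch_lV_v .
\]
The polynomials $\ch_lV_v$ generate the algebra $\Scal_v^{W_v}$. In type $C$ they are multiples of the even power sums. In type $B$ we have $\ch V_v=\prod2\cosh(x_i/2)$, and all even Taylor coefficients of positive degree of $\log\cosh$ are nonzero.

\begin{lemma}\label{lem:hodge}
We have $\phi(f_lP)=0$ for all $P\in\widehat\Scal$.
\end{lemma}

\begin{proof}
We use the following theorem of K\"ohler and Maillot-R\"ossler; see \cite[\S3]{Koh05}, and \cite{MR1,MR2} for the trivial character. Let $\omega$ be the Hodge bundle of a principally polarized abelian scheme, with its Hodge metric. For even $l\ge2$ there is a universal real constant $c_l$ such that
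\begin{equation}\label{eq:KMR}
 \ach_l(\ov\omega)=a\big(c_l\ch_{l-1}(\omega)\big)\qquad\text{in }\CH^l_\Q .
\end{equation}
Let $H$ be the first de Rham cohomology. The polarization identifies $H/\omega$ with $\omega^\vee$, isometrically up to a universal factor. Hence \eqref{eq:KMR} also holds, with another universal constant, when $\ach_l(\ov\omega)$ is replaced by $\ach_l(\ov{\mathrm{gr}\,H})$.

Let $X$ be a Shimura variety of the datum $\dbf_j$, of sufficiently small level. By \cite[2.3.10]{Deligne}, it carries a principally polarized abelian scheme, defined over $\Qb$, whose monodromy representation is $\bigoplus_vV_v^{\oplus b}$ for some $b>0$. Taking powers, we may assume that $b$ is the same for all $j$. Schur's lemma gives an orthogonal decomposition
\[
 \ov{\mathrm{gr}\,H}=\bigoplus_v\ov\Vcal_v\otimes\ov U_v .
\]
Here $\Vcal_v$ is the bundle of $V_v|_M$, and $U_v$ is a constant hermitian space of dimension $b$. The class $\ch_{l-1}(\Vcal_v)$ vanishes in cohomology. So the metric on $U_v$ makes no contribution in degree $l$, and
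\[
 \ach_l(\ov{\mathrm{gr}\,H})=b\,\acw(f_l).
\]

At a non-compact place $v$, the cocharacter $\nu_j$ has weights $\pm\frac12$ on $V_v$, and $\omega$ corresponds to the weight $-\frac12$. At a compact place, the corresponding summand of $\omega$ is flat. Modulo $W$-invariants, $\ch_{l-1}(\omega)$ is therefore represented by
\[
 b\sum_\beta\Big(\frac12-\la\beta,\nu_j\ra\Big)\frac{\beta^{l-1}}{(l-1)!}\ \equiv\ -b\,\partial_{\nu_j}f_l ,
\]
where $\beta$ runs over the weights of $\bigoplus_vV_v$. It follows that
\[
 \acw(f_l)=a\big(c'_l\cw(\partial_{\nu_j}f_l)\big),
\]
with $c'_l$ independent of $j$. By \eqref{eq:hirz}, we obtain $\phi_{\dbf_j}(f_lP)=c'_l\oint P\,\partial_{\nu_j}f_l$. This is linear in $\nu_j$, and the lemma follows from \eqref{eq:relation}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:chern} in types $B$ and $C$]
Fix $v$, and let $\omega_i$ be the fundamental weights of $\Gbf_v$, dual to the simple coroots $\alpha_i^\vee$. For $w\in W_v$, put
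\[
 \lambda_w=w^{-1}\sum_{i\,:\,w^{-1}\alpha_i<0}\omega_i .
\]
By Steinberg's theorem \cite{Steinberg}, the characters $e^{\lambda_w}$ form a basis of the representation ring of $T_v$ over that of $\Gbf_v$. After completing, the series $\Asf_ve^{\lambda_w}$ form a basis of $\widehat\Scal$ over $\widehat\Scal^{W_v}$.

Let $w_0$ be the longest element of $W_v$. If $w\ne w_0$, the dominant conjugate of $\lambda_w$ is $\varrho_v$ minus a nonempty sum of fundamental weights. Hence $\lambda_w$ is singular and small at $v$. On the other hand, $\lambda_{w_0}=-\varrho_v$ is regular. The basis elements with $w\neq w_0$ thus generate the kernel of the antisymmetrization operator of $W_v$.

Modulo the $f_l$, we have $\ch_lV_v\equiv-\sum_{v'\ne v}\ch_lV_{v'}$. So, up to terms of degree greater than $m+1$, every element of $\widehat\Scal^{W_v}$ is congruent to an element of $\widehat\Scal_{\neq v}$. By Lemma \ref{lem:hodge} and Proposition \ref{prop:vanish}, the map $\phi$ kills $\widehat\Scal^{W_v}\Asf_ve^{\lambda_w}$ for all $w\ne w_0$. It therefore factors through antisymmetrization for $W_v$.

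This holds for every $v$, so $\phi$ is determined by its values on the $W$-anti-invariant polynomials of degree $m+1$. Such a polynomial is $\Pi$ times an invariant of degree one, and is zero because $\Gbf$ is semisimple.
\end{proof}

This completes the proof of Theorem \ref{thm:chern}, and by \eqref{eq:key} also that of Theorem \ref{thm:periods}.

\subsection{Quaternionic Shimura varieties}

We close by deducing the conjecture of Freixas i Montplet and Sankaran in the compact case. In the following statement $\adeg$ is the usual arithmetic degree over a number field $k$, and $X(\C)$ is the union over all complex embeddings of $k$.

\begin{corollary}\label{cor:FS}
Let $B$ be a division quaternion algebra over $F$ that is split at exactly $d\ge1$ real places. Let $X$ be a Shimura variety of $B$ at a neat level, over a number field $k$. Give $T_X$ the metric $\sum|dz_i|^2/(\mathrm{Im}\,z_i)^2$. Then
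\[
 \frac{\adeg\atd(\ov T_X)}{d\cdot\chi(X(\C),\Ocal)}\ \in\ \R/\log|\Qb^\times|
\]
depends only on $F$.
\end{corollary}

\begin{proof}
Take $G^*=SL_2$, and let $\nu_v$ be the dominant minuscule cocharacter of the factor at $v$. Each geometric component of $X$ has a finite \'etale cover that is a Shimura variety of the datum
\[
 \dbf=\Big(B^1,\ D,\ \sum_{v\in\Sigma}\nu_v\Big),
\]
where $B^1$ is the group of elements of norm one and $\Sigma$ is the set of split real places. For this datum $E_{\varrho,\nu}$ is the trivial representation. The normalized arithmetic Todd number at the given embedding is thus $\phi_\dbf(\Asf e^\varrho)$.

By Theorem \ref{thm:chern}, this number equals $\sum_{v\in\Sigma}t_v$. Here $t_v\in\Rcal$ is its value on any compact Shimura curve over $F$ that is split at $v$. Changing the embedding of $k$ replaces $X$ by a quaternionic Shimura variety for the conjugate of $\Sigma$ \cite{MS}. Averaging over the embeddings, we find that the ratio in the statement is $\frac1{2[F:\Q]}\sum_vt_v$.
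\end{proof}

For a real quadratic field, the equality of the cases $d=1$ and $d=2$ is the comparison theorem of \cite{FS}.

\end{document}
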